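# Sharp Persistence Asymptotics for Ginzburg–Landau Interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the probability that the height at the origin of a Ginzburg–Landau interface, started flat and driven by Langevin dynamics, keeps one sign up to time $T$. For every even, uniformly convex $C^2$ potential with bounded second derivative, we find the exact logarithmic asymptotics in dimensions $d\le 4$. In the plane the probability is $\exp(-(\frac{2}{3\pi^2}+o(1))\log^3T)$, whatever the potential. Even for the Gaussian interface, the work of Sakagawa and of Dembo and Mukherjee left the order undetermined between $\log^2T$ and $\log^3T$. For $d=1$ we prove that the persistence exponent is universal. For $d=3,4$ we express the rate through the effective diffusivity and one quantile of the height.

## 1. Introduction

We consider the interface $\phi_t:\mathbb Z^d\to\mathbb R$ defined by

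$$d\phi_t(x)=\sum_{y\sim x}V'\big(\phi_t(y)-\phi_t(x)\big)\,dt+\sqrt2\,d\omega_t(x),\qquad \phi_0=0. \tag{1.1}$$

The $\omega(x)$ are independent standard Brownian motions, and $V\in C^2(\mathbb R)$ is even with $0<c_-\le V''\le c_+<\infty$. Write $X_t=\phi_t(0)$. Our object is the persistence probability

$$p_T:=\mathbb P(\mathcal A_T),\qquad \mathcal A_T:=\{X_t>0\text{ for all }t\in[1,T]\}.$$

For quadratic $V$ the process is Gaussian, and the order of $-\log p_T$ is known in every dimension except $d=2$, which describes a surface in three-dimensional space. There the known bounds are $c\log^2T\le-\log p_T\le C\log^3T$ [Sa, DM]. For other potentials the Gaussian comparison inequalities behind these results are unavailable. We close the planar gap, find the constant, and remove the Gaussian assumption.

Three quantities enter the statement. The first is

$$\theta_0:=-\lim_{N\to\infty}\frac1N\log\mathbb P\big(\tilde Y_z>0\text{ for all }z\in[0,N]\big)\in(0,\infty),$$

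where $\tilde Y$ is a centered stationary Gaussian process with correlation $\sqrt{\cosh(z/2)}-\sqrt{\sinh(|z|/2)}$; see [DM]. The second is the effective diffusivity $\bar a>0$ of (1.1), recalled in Section 3.1. The third, used only for $d=3,4$, is the quantile

$$u_T:=\inf\{x:\mathbb P(X_T>x)\le q_T\},\qquad q_T:=\begin{cases}T^{-1/2},&d=3,\\ 1/\log T,&d=4.\end{cases}$$

**Theorem 1.1.** *As $T\to\infty$, we have $-\log p_T\sim\Lambda_T$, where*

$$\Lambda_T:=\begin{cases}\theta_0\log T,&d=1,\\[1mm] \dfrac{2}{3\pi^2}\log^3T,&d=2,\\[2mm] \dfrac{2\,\Gamma(1/4)^2}{\pi}\,\bar a^{3/2}\,u_T^2\sqrt T,&d=3,\\[2mm] 4\pi^2\bar a^2\,u_T^2\,\dfrac{T}{\log T},&d=4.\end{cases}$$

**Remark 1.2.** We show that $u_T^2\asymp\log(1/q_T)$, so the orders for $d=3,4$ are $\sqrt T\log T$ and $T\log\log T/\log T$. If $V(x)=x^2/2$, then $\bar a=1$ and $u_T^2\sim2(-\Delta)^{-1}(0,0)\log(1/q_T)$, so both constants are explicit. We do not treat $d\ge5$, where the Gaussian probability decays exponentially.

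The study of this problem began with Krug, Kallabis, Majumdar, Cornell, Bray and Sire [K+]. They introduced $\theta_0$ for the Edwards–Wilkinson equation and estimated $\theta_0\approx1.55$. They also simulated non-Gaussian lattice models that were expected to share the exponents of the linear equations. The survey [BMS] describes the subsequent physics literature.

Sakagawa [Sa] obtained rigorous bounds for Gaussian lattice interfaces in all dimensions. Dembo and Mukherjee [DM] proved that the Gaussian exponent exists for $d=1$ and $d\ge5$, and found the order for $d=3,4$. They point out that their main theorem does not reach $d=2$. More recently, Feldheim, Feldheim and Muirhead [FFM] obtained capacity asymptotics for stationary Gaussian processes with a power singularity in the spectrum. Their theorem covers the stationary Gaussian counterpart of $d=3$. It does not cover the logarithmic correlations of $d=2$ or the borderline case $d=4$.

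For $d\ge2$ the mechanism is entropic repulsion. The use of a capacity, and of a shift followed by the FKG inequality, comes from work on equilibrium fields above a wall [BDZ, BDG, DG]. The link between convex gradient models and homogenization is due to Naddaf and Spencer [NS] and to Giacomin, Olla and Spohn [GOS]. Armstrong and Dario [AD] combine parabolic regularity for (1.1) with concentration in the driving noise. For $d=1$ we sum over sets of exceptional scales, as Ghosal and Mukherjee [GM] do for random polynomials.

## 2. Proof Ideas

We prove the following two statements in Sections 3 and 4:

$$\underbrace{\limsup_{T\to\infty}\frac{\log p_T}{\Lambda_T}\le-1}_{\mathfrak{LimSup}},\qquad\qquad\underbrace{\liminf_{T\to\infty}\frac{\log p_T}{\Lambda_T}\ge-1}_{\mathfrak{LimInf}}.$$

The supporting lemmas are proved in Section 5.

**Step I of $\mathfrak{LimSup}$.** Add a force $F$ to the noise. The derivative of $X_t$ in the direction $F$ is given by the heat kernel of the conductances $V''(\nabla\phi)$, which is close to a deterministic kernel on large scales. We show that, with overwhelming probability, this remains true *simultaneously for all forces of moderate size* (Proposition 3.2). The only input from homogenization is a central limit theorem without a rate.

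**Step II of $\mathfrak{LimSup}$.** By Gaussian isoperimetry, it suffices to bound from below the size of a force that moves a typical noise into $\mathcal A_T$. For $d\ge2$, such a force must lift a well-spread family of deep minima, and Step I determines the cost. For $d=1$, we show that a force of norm $O(\sqrt{\log T})$ can spoil the Gaussian approximation on only a small fraction of the scales $[e^k,e^{k+1}]$.

**Step I of $\mathfrak{LimInf}$.** The heights increase with the noise, so persistence events on different time intervals are positively correlated. A crude estimate then handles the exceptional scales and the ends of $[1,T]$.

**Step II of $\mathfrak{LimInf}$.** For $d\ge2$ we apply a force that is nearly optimal for the Gaussian model. In the plane, put $g=1/(4\pi\bar a)$. The minima near time $e^z$ have depth about $\sqrt{2g}\,z$, and the covariance in logarithmic time has integral $g\pi^2/2$. The cost is therefore

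$$\frac12\int_0^{\log T}\frac{2gz^2}{g\pi^2/2}\,dz=\frac{2}{3\pi^2}\log^3T.$$

The cancellation of $g$ explains why the constant does not depend on $V$.

## 3. Upper bound

### 3.1. Notation and standard facts

Constants $c,C>0$ may change from line to line. We write $|\cdot|_p$ for $\ell^p$ norms and $B_R$ for the lattice ball of radius $R$ about the origin. Put

$$\sigma_t^2:=\int_0^t(1+r)^{-d/2}dr.$$

**Heat kernels.** An *environment* is a measurable family $a$ of time-dependent edge conductances in $[c_-,c_+]$. Let $L^a=-\nabla^*a\nabla$. Let $P^a(s,x;t,y)$ be the value at $(t,y)$ of the solution of $\partial_tv=L^av$ started from $\delta_x$ at time $s$. This kernel is doubly stochastic. The Nash–Aronson estimates [GOS, Appendix B], [DD] give $\gamma\in(0,1)$ such that, for every environment and with $r=t-s$,

$$P^a(s,x;t,y)\le\Pi_r(x-y),\qquad \Pi_r(x):=C(1+r)^{-d/2}e^{-c|x|/\sqrt{1+r}}, \tag{3.1}$$

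$$|P^a(s,x;t,y)-P^a(s,x';t,y')|\le C\big(|x-x'|+|y-y'|\big)^\gamma(1+r)^{-(d+\gamma)/2}. \tag{3.2}$$

**Equilibrium.** There is a unique ergodic gradient Gibbs measure of zero tilt and finite variance, and it is invariant for the gradient dynamics [FS]. Let $\phi^*$ solve the equation in (1.1), with the same noise, from an independent sample of this measure pinned by $\phi_0^*(0)=0$. Then $\nabla\phi^*$ is stationary and ergodic in space-time. The Brascamp–Lieb inequality gives $\mathbb E\phi_0^*(x)^2\le C\sigma_{|x|^2}^2$.

A random walk among stationary ergodic, uniformly elliptic dynamic conductances satisfies a quenched central limit theorem with a deterministic nondegenerate covariance. This is [ACDS] for $d\ge2$ and [Bi] for $d=1$. Apply it to the time reversal of $a^*=V''(\nabla\phi^*)$. By lattice symmetry the covariance is $2\bar a\,\mathrm{Id}$, and this defines $\bar a$. We may assume $\bar a\in[c_-,c_+]$.

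Let $\bar p_r$ be the kernel of $e^{r\bar a\Delta}$. The bounds (3.1) and (3.2) turn weak convergence into uniform convergence, so

$$r^{d/2}\sup_x|P^{a^*}(t-r,x;t,0)-\bar p_r(x)|\to0\quad\text{in probability as }r\to\infty. \tag{3.3}$$

The law of the left side does not depend on $t\ge r$.

**Dependence on the noise.** We work on the space of continuous noises with $\sum_xe^{-|x|}\sup_{s\le t}\omega_s(x)^2<\infty$ for all $t$. Picard iteration gives a unique solution $\phi(\omega)$, which is continuous and odd in $\omega$.

Let $H=L^2(\mathbb R_+\times\mathbb Z^d)$, with norm $\|\cdot\|$. For $F\in H$, write $\omega+F$ for the noise $\omega_t+\int_0^tF_s\,ds$. The difference $v$ of two solutions with noises $\omega+F$ and $\omega$ satisfies

$$\partial_tv=L^av+\sqrt2F, \tag{3.4}$$

where $a$ is the average of $V''$ between the two gradients. Put $a(\omega)=V''(\nabla\phi(\omega))$ and

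$$k_t(\omega)(s,x):=\sqrt2\,P^{a(\omega)}(s,x;t,0)\mathbf 1_{s\le t}.$$

Heat kernels are continuous under pointwise convergence of environments. Taking difference quotients in (3.4) therefore gives

$$X_t(\omega+F)-X_t(\omega)=\int_0^1\langle k_t(\omega+\vartheta F),F\rangle\,d\vartheta,\qquad\|k_t\|\le C\sigma_t. \tag{3.5}$$

Let $G_t$ be the height at the origin for the potential $\bar ax^2/2$ and the same noise. Its kernel is $\bar k_t(s,x)=\sqrt2\,\bar p_{t-s}(x)\mathbf 1_{s\le t}$, and its covariance is

$$\rho(t,s):=\langle\bar k_t,\bar k_s\rangle=\int_{|t-s|}^{t+s}\bar p_r(0)\,dr,\qquad\bar p_r(0)=(4\pi\bar ar)^{-d/2}\big(1+O(1/r)\big). \tag{3.6}$$

**Inequalities for the noise.** We use three standard facts. Here $\Phi$ is the standard normal distribution function.

**(G1)** Borell's isoperimetric inequality [Bo] has the following consequences. Suppose that $\mathbb P(\mathcal G)\ge1/4$, that $\lambda\ge1$, and that $\omega+F\notin\mathcal A$ whenever $\omega\in\mathcal G$ and $\|F\|\le\lambda$. Then $\mathbb P(\mathcal A)\le e^{-(\lambda-1)^2/2}$.

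If $|W(\omega+F)-W(\omega)|\le b\|F\|$, then $\mathbb P(|W-\mathbb EW|>\lambda b)\le2e^{-\lambda^2/2}$. For such $W$, the bound $\mathbb P(W\ge x)\ge1-\Phi(z)$ implies $\mathbb P(W\ge x-\lambda b)\ge1-\Phi(z-\lambda)$.

**(G2)** The Cameron–Martin formula and Hölder's inequality give, for deterministic $F$,

$$\sqrt{-2\log\mathbb P(\mathcal A)}\le\|F\|+\sqrt{-2\log\mathbb P(\omega+F\in\mathcal A)}.$$

**(G3)** For deterministic $F$ and compact intervals $J_1,\dots,J_n$, the variables $\min_{J_i}X(\omega+F)$ are associated. To see this, interpolate the noise linearly on a time grid, keeping finitely many sites. By (3.5), the minima become increasing functions of finitely many independent increments. Association survives the passage to the limit.

### 3.2. Comparison with the Gaussian interface

**Lemma 3.1.** *Put $\varpi_t=t^{(1-\gamma)/4}$ if $d=1$, and $\varpi_t=1$ otherwise. For $0<\tau\le t$, the oscillation of $X$ on $[t-\tau,t]$ exceeds $\lambda\tau^{\gamma/4}\varpi_t$ with probability at most $Ce^{-c\lambda^2}$. The same holds for $G$.*

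Set $Z=X-G$ and $\mathcal E_t=k_t-\bar k_t$, and define

$$D(t,r;\omega):=(1+r)^{d/2}\sup_x\big|P^{a(\omega)}(t-r,x;t,0)-\bar p_r(x)\big|\le C.$$

Suprema of $D(t,r;\omega+F)$ over sets of forces are lower semicontinuous in $\omega$, hence measurable. Pairing an $\ell^\infty$ norm with an $\ell^1$ norm gives

$$|\langle\mathcal E_t,\mathcal E_s\rangle|\le4\int_{t-s}^tD(t,r)(1+r)^{-d/2}dr\qquad(s\le t). \tag{3.7}$$

The following is our main estimate.

**Proposition 3.2.** *Fix $\varepsilon>0$ and $\beta\in(0,1)$, with $\beta=3/4$ if $d=1$. There is $c_1>0$ with the following property. For all large $n$ there is an event $\mathcal H_n$, with $\mathbb P(\mathcal H_n^c)\le\exp(-c_1n^\beta/\sigma_n^2)$, on which*

$$D(t,r;\omega+F)\le\varepsilon$$

*whenever $t\ge n$, $t^\beta\le r\le t$, and $F\in H$ satisfies one of these conditions:*

*(a) $\|F\|^2\le c_1n^\beta/\sigma_n^2$;*

*(b) $d=4$ and $\displaystyle\sup_{R\ge n^\beta}\frac1R\int_{|s-t|\le R}|F_s|_2^2\,ds\le c_1$.*

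Both conditions pass from $F$ to $\vartheta F$ for $\vartheta\in[0,1]$, so the proposition applies under the integral in (3.5).

**Lemma 3.3.** *Let $J_k=[e^k,e^{k+1}]$. If $d=1$, then $\max_{t\in J_k}t^{-1/4}|Z_t|\to0$ in probability. If $d=2$, then $Z_t/\log t\to0$ almost surely.*

*Proof.* Fix $\eta>0$. On $\mathcal H_t$, for $\|F\|\le\log t$, (3.7) gives

$$\|\mathcal E_t(\omega+F)\|^2\le4\varepsilon\sigma_t^2+C\sigma_{t^\beta}^2\le\eta^2\sigma_t^2.$$

The last inequality holds for large $t$ if $\varepsilon$ is small and, when $d=2$, $\beta$ is small. Since $Z_t$ is symmetric, we can apply (G1) to $\mathcal H_t\cap\{Z_t\le0\}$. This yields

$$\mathbb P(|Z_t|>\eta\lambda\sigma_t)\le2e^{-(\lambda-1)^2/2}\qquad(1\le\lambda\le\log t).$$

For $d=1$, use this on a finite grid in $J_k$ and apply Lemma 3.1 between grid points. For $d=2$, take $\lambda=3\sqrt{\log t}$ at integer times, apply Lemma 3.1 on unit intervals, and use the Borel–Cantelli lemma. ∎

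### 3.3. Proof of $\mathfrak{LimSup}$ for $d=1$

Let $Y$ be the centered Gaussian process with covariance $(\pi\bar a)^{-1/2}(\sqrt{t+s}-\sqrt{|t-s|})$. Then $e^{-z/4}Y_{e^z}$ is a multiple of $\tilde Y_z$. By Slepian's inequality and subadditivity, the finite limit

$$\theta(\lambda):=-\lim_{N\to\infty}\frac1N\log\mathbb P\big(Y_t>\lambda t^{1/4}\text{ on }[1,e^N]\big)$$

exists for every $\lambda$, and $\theta(0)=\theta_0$.

The function $\theta$ is continuous. Indeed, the covariance $R$ of $\tilde Y$ is positive and integrable. For $N\ge1$, the function $z\mapsto\int_0^NR(z-z')dz'$ is at least $c$ on $[0,N]$, and its squared Cameron–Martin norm is at most $CN$. Thus (G2), applied to $\tilde Y$, shows that $\sqrt\theta$ is Lipschitz.

**Lemma 3.4.** *The processes $G$ and $Y$ can be coupled so that $\mathbb P(\max_{t\le e^N}|G_t-Y_t|>N)\le Ce^{-cN^2}$ for all $N$.*

We realize this coupling on an extension of the noise space.

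**Lemma 3.5.** *Fix $\delta,A>0$. Call $k$ bad if $\max_{t\in J_k}t^{-1/4}|X_t-Y_t|>2\delta$. For large $N$, the probability that more than $4\delta N$ of the indices $0\le k<N$ are bad is at most $e^{-AN}$.*

*Proof.* Let $\mathcal G$ be the part of $\mathcal H_{e^{\delta N}}$ on which $\max_{J_k}t^{-1/4}|Z_t|>\delta/2$ for at most $\delta N$ indices $k<N$. By Lemma 3.3 and Markov's inequality, $\mathbb P(\mathcal G)\to1$.

Take $\omega\in\mathcal G$ and $\|F\|\le1+\sqrt{2(A+1)N}$. At each noise $\omega+\vartheta F$, (3.7) gives

$$|\langle\mathcal E_t,\mathcal E_s\rangle|\le C\varepsilon\,s\,t^{-1/2}\qquad(e^{\delta N}\le s\le t).$$

Indeed, the range $r<t^{3/4}$ occurs only when $s>t/2$, and it contributes $O(t^{3/8})$.

Choose any times $t_k\in J_k$ for $\delta N\le k<N$. The Gram matrix of the vectors $t_k^{-1/4}\mathcal E_{t_k}$ has entries bounded by $C\varepsilon e^{-3|k-l|/4}$, so its operator norm is at most $C\varepsilon$. By (3.5) and Jensen's inequality,

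$$\sum_{\delta N\le k<N}\ \max_{t\in J_k}t^{-1/2}|Z_t(\omega+F)-Z_t(\omega)|^2\le C\varepsilon\|F\|^2.$$

If $\varepsilon$ is small in terms of $\delta$ and $A$, at most $\delta N$ terms exceed $\delta^2/4$. Hence $\max_{J_k}t^{-1/4}|Z_t(\omega+F)|>\delta$ for at most $2\delta N$ indices in $[\delta N,N)$.

By (G1), this last property holds outside an event of probability $e^{-(A+1)N}$. Now replace $G$ by $Y$ using Lemma 3.4, and count all indices $k<\delta N$ as bad. ∎

Take $N=\lfloor\log T\rfloor$. The number of sets $S\subset\{0,\dots,N-1\}$ with $|S|\le4\delta N$ is at most $e^{h(\delta)N}$, where $h(\delta)\to0$ as $\delta\to0$. Lemma 3.5 gives

$$\begin{aligned}p_T&\le e^{-AN}+\sum_S\mathbb P\big(Y_t>-2\delta t^{1/4}\text{ on }J_k\text{ for all }k<N,\ k\notin S\big)\\&\le e^{-AN}+e^{h(\delta)N}c^{-4\delta N}e^{-(\theta(-2\delta)+o(1))N}.\end{aligned} \tag{3.8}$$

The second line uses Slepian's inequality to restore the missing intervals, with $c=\mathbb P(Y>0\text{ on }J_0)>0$. Choose $A>\theta_0$ and let $\delta\to0$. ∎

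### 3.4. Proof of $\mathfrak{LimSup}$ for $d=2$

Put $g=1/(4\pi\bar a)$ and $\kappa(z)=\log\coth(|z|/2)$. The expansion $\kappa(z)=2\sum_{j\text{ odd}}e^{-j|z|}/j$ shows that $\int_{\mathbb R}\kappa=\pi^2/2$. Since $\log\frac{t+s}{|t-s|}=\kappa(\log\frac ts)$, formula (3.6) gives

$$\rho(t,s)\le C\kappa(\log\tfrac ts),\qquad\rho(t,s)=(g+o(1))\,\kappa(\log\tfrac ts)\quad\text{as }|t-s|\to\infty. \tag{3.9}$$

**Lemma 3.6.** *Fix $\eta\in(0,1)$ and $K>0$. The following hold as $z\to\infty$.*

*(i) With probability tending to one, $G\ge-(1+\eta)\sqrt{2g}\,z$ on $[e^z,e^{z+K}]$.*

*(ii) Uniformly over intervals $J\subset[e^z,e^{z+1}]$ of length at least $e^{z-\sqrt z}$, we have $\mathbb P(\min_JG>-(1-\eta)\sqrt{2g}\,z)\le e^{-c_\eta z}$.*

Let $L=\log T$ and $h=L^{-2}$. Consider the points $z_j=jh$ in $[\delta L,L-h]$, and let $t_j=t_j(\omega)$ minimize $X(\omega)$ on $[e^{z_j},e^{z_j+h}]$. Put

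$$W=\sum_jhz_j^2\sim\tfrac13(1-\delta^3)L^3.$$

Take $\beta=1/2$. Let $\mathcal G$ be the part of $\mathcal H_{T^\delta}$ on which $X_{t_j}\le-(1-2\eta)\sqrt{2g}\,z_j$ for every $j$. There are at most $L^3$ indices, so Lemmas 3.3 and 3.6 give $\mathbb P(\mathcal G)\to1$.

For $\omega\in\mathcal G$, $\|F\|\le L^2$ and $\vartheta\in[0,1]$, we claim that

$$\Big\|\sum_jhz_j\bar k_{t_j}\Big\|^2\le\Big(\frac{g\pi^2}2+o(1)\Big)W,\qquad\Big\|\sum_jhz_j\mathcal E_{t_j}(\omega+\vartheta F)\Big\|^2\le(C\varepsilon+o(1))W. \tag{3.10}$$

Expand the squares. All inner products are $O(L)$, so the pairs with $|i-j|\le1$ contribute $O(L^2)=o(W)$.

For the other pairs, $|t_i-t_j|\ge\max(t_i,t_j)^{1/2}$. By (3.9) and (3.7), the two inner products are at most $\kappa((|i-j|-1)h)$ times $g+o(1)$ and $4\varepsilon$, respectively. The claim now follows from $2z_iz_j\le z_i^2+z_j^2$ and $\sum_{m\ge1}h\kappa(mh)\le\pi^2/4$.

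If also $\omega+F\in\mathcal A_T$, then (3.5) and (3.10) give

$$(1-2\eta)\sqrt{2g}\,W\le\sum_jhz_j\big(X_{t_j}(\omega+F)-X_{t_j}(\omega)\big)\le\|F\|\sqrt W\big(\pi\sqrt{g/2}+C\sqrt\varepsilon+o(1)\big).$$

Thus $\|F\|\ge(1-\eta')\frac2\pi\sqrt W$, where $\eta'\to0$ as $\eta,\varepsilon\to0$. This bound is smaller than $L^2$, so (G1) yields

$$-\log p_T\ge\big((1-\eta')^2-o(1)\big)\frac{2W}{\pi^2}.$$

Let $\eta,\varepsilon,\delta\to0$. ∎

### 3.5. Proof of $\mathfrak{LimSup}$ for $d=3,4$

Write $u=u_T$ and $q=q_T$, and put $I(\tau)=\int_0^\tau(1+r)^{1-d/2}dr$. For $d=3$, define

$$g_T=\frac{2}{(4\pi\bar a)^{3/2}\sqrt T},\quad\mathcal Kf(x)=\int_0^1\Big(\frac1{\sqrt{|x-y|}}-\frac1{\sqrt{x+y}}\Big)f(y)\,dy,\quad\mathfrak c=\frac{\Gamma(1/4)^2}{\pi^{5/2}}.$$

For $d=4$, define

$$g_T=\frac{2\log T}{(4\pi\bar a)^2T},\qquad\mathcal Kf=f,\qquad\mathfrak c=1.$$

In both cases,

$$\Lambda_T=\frac{\mathfrak cu^2}{2g_T},\qquad g_T\asymp\frac{I(T)}T,\qquad q\asymp\frac1{I(T)}.$$

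We take $\beta=3/4$ when $d=3$, and $\beta$ small when $d=4$. Then $\limsup I(T^\beta)/I(T)$ is as small as we please.

**Lemma 3.7.** *We have $u^2\asymp\log(1/q)$. For each $\eta\in(0,1/2)$ there is $\alpha\in(0,1)$ such that the following hold as $T\to\infty$.*

*(i) For every interval $J\subset[\log T,T]$ of length at most one, $\mathbb P(\min_JX\le-(1+2\eta)u)\le C_\eta q$.*

*(ii) Uniformly over intervals $J\subset[0,T]$ of length $\ell:=q^{\alpha-1}$, we have $\mathbb P(\min_JX\le-(1-2\eta)u)\to1$.*

**Lemma 3.8.** *For $\eta,\delta\in(0,1/2)$ there is a continuous $f\ge0$, with compact support in $(0,1)$, such that*

$$\int f\ge(1-\eta)\mathfrak c,\qquad\int f\,\mathcal Kf\le\mathfrak c,\qquad\mathcal Kf\ge1-\eta\text{ on }[\delta,1-\delta].$$

Fix such an $f$. The constants $C$ below may depend on $f$, but not on $\varepsilon$ or $\beta$.

Give the cell $[j\ell,(j+1)\ell]$ the weight $w_j=\frac\ell Tf(j\ell/T)$, and let $t_j$ minimize $X(\omega)$ on it. The cells of positive weight lie in $[\delta'T,T]$ for some $\delta'>0$. Let $S$ be the set of those cells with $X_{t_j}\le-(1-2\eta)u$. By Lemma 3.7(ii) and Markov's inequality, the event

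$$\mathcal G=\mathcal H_{\delta'T}\cap\Big\{\sum_{j\in S}w_j\ge(1-2\eta)\mathfrak c\Big\}$$

has probability tending to one.

Both $\rho(t,s)$ and $|\langle\mathcal E_t,\mathcal E_s\rangle|$ are at most $C(1+|t-s|)^{1-d/2}$. There is one point $t_j$ in each cell, so for every $i$ and $\tau$,

$$\sum_{j:|t_j-t_i|\le\tau}w_j(1+|t_i-t_j|)^{1-d/2}\le C\,\frac{\ell+I(\tau)}T,\qquad\text{and}\quad\ell=o(I(T)). \tag{3.11}$$

We first show that

$$\Big\|\sum_{j\in S}w_j\bar k_{t_j}\Big\|^2\le\sum_{i,j}w_iw_j\rho(t_i,t_j)\le(\mathfrak c+o(1))g_T. \tag{3.12}$$

For $d=3$, the pairs at distance at most $\zeta T$ contribute at most $(C\sqrt\zeta+o(1))g_T$, by (3.11). By (3.6), the other pairs form a Riemann sum bounded by $(\int f\mathcal Kf+o(1))g_T$. Let $\zeta\to0$.

For $d=4$, the pairs with $|i-j|\le1$ contribute $o(g_T)$. The others satisfy

$$\rho(t_i,t_j)\le\frac{1+o(1)}{(4\pi\bar a)^2(|i-j|-1)\ell}.$$

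Now use $2w_iw_j\le w_i^2+w_j^2$ and $\sum w_j^2\sim\frac\ell T\int f^2$. This proves (3.12).

Next take $\omega\in\mathcal G$ and $\|F\|^2\le2\Lambda_T$. For $d=3$, condition (a) of Proposition 3.2 holds. For $d=4$, we have $\|F\|^2=o(T)$. If condition (b) fails at $t_j$, then the Hardy–Littlewood maximal function of $s\mapsto|F_s|_2^2$ exceeds $c_1/4$ on the whole cell. By the weak type inequality, such cells have total weight $o(1)$.

If the later of two points satisfies (a) or (b), and their distance exceeds $T^\beta$, then (3.7) gains a factor $\varepsilon$. Therefore (3.11) gives

$$\Big\|\sum_{j\in S}w_j\mathcal E_{t_j}(\omega+\vartheta F)\Big\|^2\le Cg_T\Big(\varepsilon+\frac{I(T^\beta)}{I(T)}+o(1)\Big)\le\eta^2\mathfrak cg_T$$

for suitable $\varepsilon$ and $\beta$. If $\omega+F\in\mathcal A_T$, then (3.5) implies

$$(1-2\eta)^2\mathfrak cu\le(1+\eta+o(1))\sqrt{\mathfrak cg_T}\,\|F\|.$$

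Apply (G1) and let $\eta\to0$. ∎

## 4. Lower bound

### 4.1. A crude estimate

By (3.1), there is $A_0$ such that $x\mapsto P^a(t-r,x;t,0)$ always gives mass at least $1/2$ to $B_{A_0\sqrt{1+r}}$. Let $1\le\tau\le t_0$, and let $w\ge0$ be nonincreasing with bounded support. For $F(s,x)=w(|x|)\mathbf 1_{|s-t_0|\le\tau}$, formula (3.5) gives

$$X_t(\omega+F)-X_t(\omega)\ge\frac12\int_0^\tau w\big(A_0\sqrt{1+r}\big)\,dr\qquad(t_0\le t\le t_0+\tau). \tag{4.1}$$

**Lemma 4.1.**

*(i) On each compact subinterval of $[1,\infty)$, the process $X$ is positive with positive probability.*

*(ii) If $d=1$, then $\inf_{k\ge0}\mathbb P(X>0\text{ on }J_k)>0$.*

*(iii) If $d=3,4$, $T$ is large and $1\le\tau\le t_0\le T$, then*

$$-\log\mathbb P\big(X>0\text{ on }[t_0,t_0+\tau]\big)\le Cu^2\tau/I(\tau).$$

*Proof.* Part (i) follows from (4.1) with a large $w$, together with (G2) and (G3).

For (ii), take $t_0=\tau$ and $w=b\tau^{-3/4}\mathbf 1_{[0,A_0\sqrt{2\tau}]}$. Then $\|F\|\le Cb$, and the lift in (4.1) is at least $b\tau^{1/4}/2$. For a large constant $b$, Lemma 3.1 shows that this exceeds $\max_{[0,2\tau]}|X|$ with probability at least $1/2$. Apply (G2), and use (G3) to cover $J_k$ by two such intervals.

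For (iii), take $w(z)=b(1+z)^{2-d}\mathbf 1_{z\le A_0\sqrt{1+\tau}}$. The lift is at least $cbI(\tau)$, and $\|F\|^2\le Cb^2\tau I(\tau)$. Choose $b=C'u/I(\tau)$ with $C'$ large. By (G1), Lemma 3.1 and $u^2\asymp\log(1/q)$, the shifted process is positive on each unit subinterval with probability at least $1-q$. By (G3), it is positive throughout with probability at least $e^{-C\tau q}$. Since $q\le C/I(\tau)$, the claim follows from (G2). ∎

### 4.2. Proof of $\mathfrak{LimInf}$ for $d=1$

Take $N=\lceil\log T\rceil$ and exchange the roles of $X$ and $Y$ in (3.8). The missing intervals are now restored by (G3) and Lemma 4.1(ii). We obtain

$$e^{-(\theta(2\delta)+o(1))N}\le e^{-AN}+e^{h(\delta)N}c^{-4\delta N}p_T.$$

Choose $A>\theta(2\delta)$, and then let $\delta\to0$. ∎

### 4.3. Proof of $\mathfrak{LimInf}$ for $d=2$

Fix $\eta>0$, then a large $A$, and then $K>0$. For the block $[e^m,e^{m+K}]$, use the force

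$$F=b\int_{m-A}^{m+K+A}\bar k_{e^z}\,dz,\qquad b=(1+3\eta)\frac{\sqrt{2g}\,m}{g\pi^2/2}.$$

By (3.9) and dominated convergence, as $m\to\infty$,

$$\|F\|^2\le(1+o(1))(1+3\eta)^2\frac4{\pi^2}(K+2A)m^2.$$

If $A$ is large in terms of $\eta$, then uniformly for $t$ in the block,

$$\langle\bar k_t,F\rangle\ge bg\Big(\int_{-A}^A\kappa-o(1)\Big)\ge(1+2\eta)\sqrt{2g}\,m.$$

It remains to bound the error. The estimate $|\bar p_r|_2\le Cr^{-1/2}$ gives $|F_s|_2\le C_{K,A}\,be^{-m/2}$ for all $s$. We also have $|\mathcal E_t(t-r,\cdot)|_2^2\le4D(t,r)/(1+r)$. On $\mathcal H_{e^m}$, with $\beta=1/2$, it follows that

$$|\langle\mathcal E_t(\omega+\vartheta F),F\rangle|\le C_{K,A}\,be^{-m/2}\big(\sqrt{\varepsilon t}+t^{1/4}\big)<\eta\sqrt{2g}\,m,$$

provided $\varepsilon$ is small and $m$ is large.

The force therefore lifts the whole block by more than $(1+\eta)\sqrt{2g}\,m$. By Lemmas 3.3 and 3.6(i), $X(\omega+F)$ is positive on the block with probability tending to one. Hence (G2) gives

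$$-\log\mathbb P\big(X>0\text{ on }[e^m,e^{m+K}]\big)\le(1+o(1))(1+3\eta)^2\frac2{\pi^2}(K+2A)m^2.$$

Using (G3), sum over $m=0,K,2K,\dots$ up to $\log T$. Lemma 4.1(i) covers the first finitely many blocks. Since $\sum m^2\sim\log^3T/(3K)$, we obtain

$$-\log p_T\le(1+o(1))(1+3\eta)^2(1+2A/K)\Lambda_T.$$

Let $K\to\infty$, and then $\eta\to0$. ∎

### 4.4. Proof of $\mathfrak{LimInf}$ for $d=3,4$

Take $f$ from Lemma 3.8, and set

$$F=\frac bT\int_0^Tf(s/T)\bar k_s\,ds,\qquad b=\frac{(1+4\eta)u}{(1-\eta)g_T}.$$

By (3.6), $\langle\bar k_t,F\rangle=bg_T(\mathcal Kf(t/T)+o(1))$, uniformly for $t/T$ in compact subsets of $(0,1)$. With $J=[\delta T,(1-\delta)T]$, this gives

$$\|F\|^2\le(1+o(1))\Big(\frac{1+4\eta}{1-\eta}\Big)^22\Lambda_T,\qquad\langle\bar k_t,F\rangle\ge(1+3\eta)u\quad\text{on }J.$$

Moreover, $0\le F(s,x)\le CbT^{-1}\int_0^T\bar p_r(x)dr$, and so

$$F(s,x)\le\frac{Cb}T(1+|x|)^{2-d},\qquad|F_s|_2^2\le\frac{Cb^2I(T)}{T^2}\le\frac{Cu^2}{I(T)}\to0.$$

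Thus Proposition 3.2 applies with $n=\delta T$, through (a) if $d=3$ and through (b) if $d=4$.

Taking the geometric mean of (3.1) and the definition of $D$ gives $|\mathcal E_t(t-r,x)|\le\sqrt{D(t,r)}\,\Pi_r(x)$, with new constants in $\Pi$. Also $\sum_x\Pi_r(x)(1+|x|)^{2-d}\le C(1+r)^{1-d/2}$. On $\mathcal H_{\delta T}$, for $t\in J$, we conclude that

$$|\langle\mathcal E_t(\omega+\vartheta F),F\rangle|\le\frac{Cb}T\big(\sqrt\varepsilon\,I(T)+I(T^\beta)\big)\le\eta u$$

for suitable $\varepsilon$ and $\beta$. On this event the force lifts $X$ by at least $(1+2\eta)u$ throughout $J$.

We have $\mathbb P(\mathcal H_{\delta T}^c)=o(q)$. By Lemma 3.7(i), $X(\omega+F)$ is therefore positive on each unit subinterval of $J$ with probability at least $1-C_\eta q$. By (G3), it is positive on all of $J$ with probability at least $e^{-C_\eta Tq}=e^{-o(\Lambda_T)}$. Now (G2) gives

$$-\log\mathbb P(X>0\text{ on }J)\le(1+o(1))\Big(\frac{1+4\eta}{1-\eta}\Big)^2\Lambda_T.$$

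Finally, apply Lemma 4.1(iii) to $[(1-\delta)T,T]$ and to dyadic intervals covering $[1,\delta T]$. The total cost is at most $Cu^2\delta T/I(\delta T)\le C\sqrt\delta\,\Lambda_T$, with $C$ independent of $\delta$ and $f$. Combine the intervals by (G3), and let $\eta,\delta\to0$. ∎

## 5. Supporting lemmas

### 5.1. Proof of Lemma 3.1

Let $s=t-\tau$. We have $\sum_y|y|^\gamma P^a(s,y;t,0)\le C\tau^{\gamma/2}$. This follows from (3.1) when $\tau\ge1$, and from the bounded jump rates when $\tau<1$. The Chapman–Kolmogorov equation and (3.2) then give

$$|k_t(s-r,\cdot)-k_s(s-r,\cdot)|_\infty\le C\tau^{\gamma/2}(1+r)^{-(d+\gamma)/2}.$$

The corresponding $\ell^1$ norm is bounded, so

$$\|k_t-k_s\|^2\le C\sigma_\tau^2+C\tau^{\gamma/2}\int_0^s(1+r)^{-(d+\gamma)/2}dr\le C\tau^{\gamma/2}\varpi_t^2.$$

By (G1), the centered increment $X_t-X_s$ is sub-Gaussian with this variance bound. Dudley's chaining inequality gives the lemma. The process $G$ is the special case of a quadratic potential. ∎

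### 5.2. Proof of Proposition 3.2

We begin with two deterministic estimates.

*Caccioppoli's inequality.* Suppose that $\partial_tv=L^av+h$ on an interval $J$ starting at $s_0$. Let $0\le\chi\le1$ satisfy $|\nabla\chi|\le b$, and let $U$ be the set of sites within distance one of its support. If $\chi$ has finite support or $v\in C(J;\ell^2)$, then

$$\int_J|\nabla(\chi v)|_2^2\le C\Big(|\chi v_{s_0}|_2^2+b^2\int_J\sum_Uv^2+\int_J\sum\chi^2|vh|\Big). \tag{5.1}$$

To prove this, differentiate $|\chi v|_2^2$ and use, on each edge $xy$, the identity

$$\nabla v\,\nabla(\chi^2v)=(\nabla(\chi v))^2-v(x)v(y)(\nabla\chi)^2.$$

*Meyers' estimate.* There is $p>2$ such that, if $\partial_tv=L^av$ and $v_0$ has finite support, then

$$\int_0^r|\nabla v_s|_p^p\,ds\le Cr\,|\nabla v_0|_p^p. \tag{5.2}$$

We recall Meyers' perturbation argument. Rescale time so that $c_+=1$. The operator $\mathcal T=\nabla(\partial_t-\Delta)^{-1}\nabla^*$, with zero initial data, is a contraction on $L^2$. It factors as

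$$\mathcal T=\mathcal R\,(-\Delta)(\partial_t-\Delta)^{-1}\mathcal R^*,\qquad\mathcal R=\nabla(-\Delta)^{-1/2}.$$

The Riesz transforms $\mathcal R$ and $\mathcal R^*$ are bounded on $\ell^4$ by the Marcinkiewicz multiplier theorem. The middle factor is bounded on $L^4$ by maximal regularity for symmetric Markov semigroups [La]. By interpolation, $(1-c_-)\|\mathcal T\|_{L^p\to L^p}<1$ for some $p>2$. The function $w=v-v_0$ satisfies $\nabla w=\mathcal T((1-a)\nabla w-a\nabla v_0)$, and (5.2) follows.

**Lemma 5.1.** *For $\varepsilon>0$ there are $M,\delta,r_0>0$ with the following property. Let $r\ge r_0$, and let $Q$ be the product of $[0,r]$ with the set of edges inside $B_{M\sqrt r}$. If two environments satisfy $\|a-a'\|_{L^1(Q)}\le\delta r^{1+d/2}$, then*

$$\sup_x|P^a(0,x;r,0)-P^{a'}(0,x;r,0)|\le\varepsilon r^{-d/2}.$$

*Proof.* By (3.1), we may assume $|x|\le A\sqrt r$, where $A=A(\varepsilon)$. Replace the point masses at $x$ and $0$ by tent functions $f_1$ and $f_2$ of total mass one and radius $\zeta\sqrt r$. By (3.2), this changes the difference by at most $C\zeta^\gamma r^{-d/2}$. Fix $\zeta<1$ with $C\zeta^\gamma\le\varepsilon/2$.

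Solve $\partial_tv=L^av$ with $v_0=f_1$, and $-\partial_tv'=L^{a'}v'$ with $v'_r=f_2$. The smoothed difference is

$$\langle f_2,v_r\rangle-\langle v'_0,f_1\rangle=\int_0^r\sum(a'-a)\nabla v\,\nabla v'.$$

The energy inequality and (5.2) give

$$\|\nabla v'\|_{L^2}\le C_\zeta r^{-d/4},\qquad\|\nabla v\|_{L^p}\le C_\zeta r^{-(d+1)/2+(1+d/2)/p}.$$

By Hölder's inequality, the contribution of $Q$ is at most $C_\zeta\delta^{1/2-1/p}r^{-d/2}$.

For the complement, take $M>2(A+1)$. Apply (5.1) with a cutoff that vanishes on $B_{M\sqrt r/2}$ and equals one outside $B_{M\sqrt r-1}$. This gives $\|\nabla v\|_{L^2(Q^c)}\le C_\zeta M^{-1}r^{-d/4}$, so $Q^c$ contributes at most $C_\zeta M^{-1}r^{-d/2}$. Choose $M$ large and $\delta$ small. ∎

For $1\le r\le t$, define the seminorm

$$[F]_{t,r}:=r^{-1/2}\sup_{t-r\le s\le t}\int_0^s(1+s-s')^{-d/4}|F_{s'}|_2\,ds'+r^{-d/4}\|F\mathbf 1_{[t-r,t]}\|.$$

The Cauchy–Schwarz inequality gives

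$$[F]_{t,r}\le C\sigma_tr^{-1/2}\|F\|. \tag{5.3}$$

**Lemma 5.2.** *For $\varepsilon>0$ there are $b,c>0$ such that, for all $1\le r\le t$,*

$$\mathbb P\Big(\sup_{[F]_{t,r}\le b}D(t,r;\omega+F)>\varepsilon\Big)\le2\exp(-cr/\sigma_t^2).$$

*Proof.* We may assume that $r/\sigma_t^2$, and hence $r$, is large. We first show that for small $b$ the event

$$\mathcal G=\Big\{\sup_{[F]_{t,r}\le2b}D(t,r;\omega+F)\le\varepsilon\Big\}$$

has probability at least $1/2$. Take $M$ and $\delta$ from Lemma 5.1 for $\varepsilon/4$, and translate $Q$ to the time interval $[t-r,t]$.

Write $v=\phi(\omega+F)-\phi^*=\psi+w$, where

$$\psi=\phi(\omega+F)-\phi(\omega),\qquad w=\phi(\omega)-\phi^*.$$

By (3.4) and (3.1), $|\psi_s|_\infty\le C\sqrt r\,[F]_{t,r}$ for $s\in[t-r,t]$. The function $w$ solves (3.4) without a force. By Jensen's inequality,

$$\mathbb Ew_s(y)^2\le\sum_x\Pi_s(x-y)\,\mathbb E\phi_0^*(x)^2\le C_M\sigma_t^2\qquad(s\le t,\ |y|\le3M\sqrt r).$$

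Apply (5.1) to $v$, with a cutoff equal to one on $B_{M\sqrt r}$ and supported in $B_{2M\sqrt r}$. Using $2|vF|\le v^2/r+rF^2$, we find

$$r^{-1-d/2}\|\nabla v\|_{L^2(Q)}^2\le C_M[F]_{t,r}^2+W. \tag{5.4}$$

Here $W\ge0$ collects the terms in $w$. It does not depend on $F$, and $\mathbb EW\le C_M\sigma_t^2/r$.

Since $V''$ is bounded and continuous, for any $\zeta,A>0$ we have

$$|a(\omega+F)-a^*|\le\zeta+c_+\mathbf 1_{|\nabla\phi^*|>A}+C_{\zeta,A}|\nabla v|^2.$$

Choose $\zeta$ small and $A$ large. Then choose $b$ small, and take $r/\sigma_t^2$ large. By stationarity, (5.4) and Markov's inequality, with probability at least $3/4$ the hypothesis of Lemma 5.1 holds for $a(\omega+F)$ and $a^*$, simultaneously for all $F$ with $[F]_{t,r}\le2b$. By (3.3), the kernel of $a^*$ is within $\varepsilon r^{-d/2}/4$ of $\bar p_r$ with probability at least $3/4$. Thus $\mathbb P(\mathcal G)\ge1/2$.

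Now let $\omega\in\mathcal G$ and $\|F'\|\le c'b\sqrt r/\sigma_t$, with $c'$ small. Then $[F']_{t,r}\le b$ by (5.3). By the triangle inequality, $\omega+F'$ lies outside the event in the statement. The lemma follows from (G1). ∎

We can now prove the proposition. Take $b$ from Lemma 5.2 for $\varepsilon/2$. Let $\mathcal H_n$ be the event that $D(t,r;\omega+F)\le\varepsilon/2$ for all integers $t\ge n-1$ and $r\in[t^\beta-1,t]$, and all $F$ with $[F]_{t,r}\le b$. Since $t^\beta/\sigma_t^2$ grows like a positive power of $t$, up to a logarithm, a union bound gives the stated probability.

By (3.2), both time derivatives of the heat kernel are $O(r^{-(d+\gamma)/2})$. Hence $D(t,r)\le D(\lfloor t\rfloor,\lfloor r\rfloor)+Cr^{-\gamma/2}$. It remains to check that $[F]_{\lfloor t\rfloor,\lfloor r\rfloor}\le b$ when $c_1$ is small.

Under (a), this follows from (5.3). Under (b), we have $\int_{s-R}^s|F_{s'}|_2^2ds'\le Cc_1R$ for all $R\ge r$ and $s\in[t-2r,t]$. In the integral defining the seminorm, the range $s-s'\le r$ therefore contributes at most $C\sqrt{c_1r}$. Each of the $O(\log t)$ remaining dyadic ranges contributes at most $C\sqrt{c_1}$. The last term of the seminorm is at most $C\sqrt{c_1/r}$. Since $\log t\le\sqrt r$ for large $n$, the seminorm is at most $C\sqrt{c_1}$. ∎

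### 5.3. Proof of Lemma 3.4

For a measure $\nu$ on $(0,\infty)$, let $U^\nu$ be the centered Gaussian process with covariance

$$\int\frac{e^{-\lambda|t-s|}-e^{-\lambda(t+s)}}\lambda\,\nu(d\lambda).$$

The process $G$ corresponds to the measure $\nu_1$ with density $1/(\pi\sqrt{\lambda(4\bar a-\lambda)})$ on $(0,4\bar a)$. The process $Y$ corresponds to $\nu_2$ with density $1/(\pi\sqrt{4\bar a\lambda})$ on $(0,\infty)$.

Couple them through a common independent summand $U^{\nu_1\wedge\nu_2}$. Their difference then has the law of $U^\nu$, where $\nu=|\nu_1-\nu_2|$. The density of $\nu$ is locally integrable, is $O(\lambda^{1/2})$ at zero, and is $O(\lambda^{-1/2})$ at infinity. So $U^\nu$ has bounded variance, and

$$\mathbb E(U_t^\nu-U_s^\nu)^2\le2\int\min(|t-s|,\lambda^{-1})\,\nu(d\lambda)\le C|t-s|^{1/2}.$$

Its maximum on each unit interval is therefore uniformly sub-Gaussian. A union bound over $\lceil e^N\rceil$ intervals completes the proof. ∎

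### 5.4. Proof of Lemma 3.6

By (3.6), $\operatorname{Var}G_t=g\log t+O(1)$ for $t\ge1$. Part (i) follows from a union bound over integer times and Lemma 3.1.

For (ii), formula (3.6) gives

$$\mathbb E(G_t-G_s)^2=2g\log(1+|t-s|)+O(1)\qquad(s,t\in J).$$

Fix a large even integer $b$ and a large constant $A$. Consider the points $\min J+A\sum_{i=1}^mj_ib^i$ with digits $0\le j_i<b/2$, where $m$ is maximal subject to $Ab^{m+1}\le|J|$. Thus $m\log b\sim z$.

Two points whose highest differing digit is the $i$th are at distance at least $Ab^i/2$. If $A$ is large, the mean square of their increment is at least $2gi\log b$. This is the corresponding quantity for a Gaussian branching random walk with $b/2$ children, step variance $g\log b$ and depth $m$.

The expected maximum of that walk is asymptotic to $m\sqrt{2g\log b\,\log(b/2)}$; see [Sh]. For $b$ large, the Sudakov–Fernique inequality gives $\mathbb E\max_JG\ge(1-\eta/2)\sqrt{2g}\,z$. Since the variances are $O(z)$, part (ii) follows from (G1) and symmetry. ∎

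### 5.5. Proof of Lemma 3.7

The variable $X_T$ is symmetric and has a bounded Lipschitz constant. So (G1) gives $u^2\le C\log(1/q)$. By (4.1) with $\tau=1$, a force of norm $C\lambda$ raises $X_T$ by at least $\lambda$. Then (G2) gives $\mathbb P(X_T\ge\lambda)\ge e^{-C(1+\lambda)^2}$, whence $u^2\ge c\log(1/q)$.

Since $\mathbb P(X_T\ge u)\ge q$, the last assertion of (G1) gives $\alpha\in(0,1/4)$ such that, for large $T$,

$$\mathbb P\big(X_T\ge(1-\eta/2)u\big)\ge q^{1-4\alpha}. \tag{5.5}$$

For $1\le m\le t$, let $X_t^{(m)}$ be the height at time $t$ when the interface is restarted flat at time $t-m$. It has the law of $X_m$ and depends only on the noise increments in $[t-m,t]$. By (3.4) and (3.1),

$$|X_t-X_t^{(m)}|\le W:=\sum_x\Pi_m(x)|\phi_{t-m}(x)|,\qquad\mathbb EW\le C.$$

For every environment, the function $y\mapsto\sum_x\Pi_m(x)P^a(t-m-r,y;t-m,x)$ has bounded $\ell^1$ norm. Its supremum is at most $C(m+r)^{-d/2}$. Hence the squared Lipschitz constant of $W$ is at most $Cm^{1-d/2}$. By (G1), there is $m_0$ such that, for $m\ge m_0$ and large $T$,

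$$\mathbb P\big(|X_t-X_t^{(m)}|>\eta u/2\big)\le2e^{-c\sqrt m\,\eta^2u^2}\le q^2. \tag{5.6}$$

Take $t=T$ and use (5.5) and the definition of $u$. For $m_0\le m\le T$, we obtain

$$\mathbb P\big(X_m>(1+\eta)u\big)\le2q,\qquad\mathbb P\big(X_m\ge(1-\eta)u\big)\ge q^{1-3\alpha}. \tag{5.7}$$

The same bounds hold for $-X_m$.

For (i), use (5.7) on a grid of small fixed mesh $\tau$ in $J$. By Lemma 3.1, the probability is at most

$$C\tau^{-1}\big(q+\exp(-c\eta^2u^2\tau^{-\gamma/2})\big)\le C_\eta q.$$

For (ii), take $m=q^{-\alpha}$. The interval $J$ contains $\lfloor q^{2\alpha-1}\rfloor$ times $t\ge m$ spaced by $m$. The variables $X_t^{(m)}$ at these times are independent. By (5.7), one of them is at most $-(1-\eta)u$, except with probability $\exp(-cq^{-\alpha})$. By (5.6), all of them are within $\eta u/2$ of the true heights, except with probability $q$. ∎

### 5.6. Proof of Lemma 3.8

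It suffices to find a continuous $f_*\ge0$ on $(0,1)$ with $\mathcal Kf_*=1$ on $(0,1)$ and $\int f_*=\mathfrak c$. Indeed, multiply $f_*$ by compactly supported cutoffs increasing to one. The resulting functions satisfy $\int f\mathcal Kf\le\int f\le\mathfrak c$. Monotone convergence and Dini's theorem give the other two properties.

For $d=4$, take $f_*=1$. For $d=3$, we use a Copson-type factorization of the kernel:

$$\frac1{\sqrt{|x-y|}}-\frac1{\sqrt{x+y}}=c_0\int_0^{x\wedge y}\frac{r^{3/2}\,dr}{(x^2-r^2)^{3/4}(y^2-r^2)^{3/4}},\qquad c_0=\frac{4\sqrt\pi}{\Gamma(1/4)^2}. \tag{5.8}$$

To check it for $y<x$, use the binomial series and the beta integral. With $(\cdot)_j$ denoting the rising factorial, both sides equal

$$\sum_{j\ge0}\frac{(3/4)_j(5/4)_j}{j!\,(3/2)_j}\,y^{2j+1}x^{-2j-3/2}.$$

Put

$$f_0(x)=\frac x{(1-x^2)^{1/4}}+\int_x^1\frac{x\,ds}{s^2(s^2-x^2)^{1/4}},\qquad b_0=\frac\pi{\sqrt2}.$$

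We use the two beta integrals

$$\int_r^s\frac{x\,dx}{(s^2-x^2)^{1/4}(x^2-r^2)^{3/4}}=b_0,\qquad\int_0^y\frac{r^{1/2}\,dr}{(y^2-r^2)^{3/4}}=b_0.$$

The first gives $\int_r^1f_0(x)(x^2-r^2)^{-3/4}dx=b_0/r$. The second, with (5.8), then gives $\mathcal Kf_0=c_0b_0^2$ on $(0,1)$. Finally, $\int_0^1f_0=\frac23+\frac43=2$. Thus $f_*=f_0/(c_0b_0^2)$ satisfies $\mathcal Kf_*=1$ and has integral $\Gamma(1/4)^2/\pi^{5/2}=\mathfrak c$. ∎

This completes the proof of Theorem 1.1.
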